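\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\lat}{\mathcal{L}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\basis}{\mathbf{B}}
\renewcommand{\vec}[1]{\boldsymbol{#1}}
\newcommand{\gs}[1]{\widetilde{\vec{#1}}}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\rank}{rank}
\DeclarePairedDelimiter\inner{\langle}{\rangle}

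\title{A Polynomial Bound for the Simultaneous Reduction\\ of a Lattice and Its Dual}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every lattice $\lat \subset \R^n$ has a basis $\vec{b}_1,\ldots,\vec{b}_n$ whose dual basis $\vec{b}_1^*,\ldots,\vec{b}_n^*$ satisfies
\[
    \|\vec{b}_i\| \cdot \|\vec{b}_i^*\| \leq C n^5
\]
for all $i$, where $C$ is an absolute constant. This improves Seysen's bound of $n^{O(\log n)}$. In fact, $\lat$ is the image of a lattice with an orthogonal basis under a linear map with condition number at most $Cn^5$. We also prove that $\lat$ has a basis whose Gram--Schmidt vectors satisfy $\|\gs{b}_i\| \leq n \|\gs{b}_j\|$ for all $i \leq j$, which is tight up to a constant factor.
\end{abstract}

\section{Introduction}

A basis $\basis = (\vec{b}_1,\ldots,\vec{b}_n)$ of $\R^n$ generates the lattice $\lat = \basis\Z^n$. It comes with a dual basis $\vec{b}_1^*,\ldots,\vec{b}_n^*$, which reads off coordinates, in the sense that $\vec{y} = \sum_i \inner{\vec{y},\vec{b}_i^*}\vec{b}_i$ for every $\vec{y}$. To pass between short lattice vectors and small integer coordinates in both directions, one wants to choose the basis of $\lat$ so that
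\[
    S(\basis) := \max_{i} \|\vec{b}_i\| \cdot \|\vec{b}_i^*\|
\]
is small. We always have $S(\basis) \geq 1$, with equality exactly when $\basis$ is orthogonal. The problem of how small $S(\basis)$ can be made goes back to H{\aa}stad and Lagarias~\cite{HL90}, who showed that $\exp(O(n^{1/3}))$ can always be achieved. Seysen improved this to a quasi-polynomial bound.

\begin{theorem}[\cite{Sey93}]
\label{thm:seysen}
Every lattice $\lat \subset \R^n$ has a basis $\basis$ with $S(\basis) \leq n^{O(\log n)}$.
\end{theorem}

In the other direction, a theorem of Conway and Thompson~\cite[Ch.~II, Thm.~9.5]{MH73} provides a lattice in every dimension that equals its own dual and whose non-zero vectors all have squared length $\Omega(n)$. Every basis of such a lattice has $S(\basis) = \Omega(n)$. This leaves open whether the right answer is polynomial in $n$. As far as we are aware, Theorem~\ref{thm:seysen} has remained the best upper bound, apart from the constant in the exponent (see~\cite{Maz10}). It is also the source of the quasi-polynomial factors in the work of Bennett, Dadush, and Stephens-Davidowitz on lattice distortion~\cite{BDS16} and in the discrete John theorem of Berg and Henk~\cite{BH19}.

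We prove a polynomial bound in a stronger, geometric form. Write $\kappa(T) := \|T\|\|T^{-1}\|$ for the condition number of an invertible linear map. The \emph{distortion} between two lattices of the same rank is
\[
    \cD(\lat_1,\lat_2) := \min\{\kappa(T) \ : \ T\lat_1 = \lat_2\}
    \; .
\]
A lattice is \emph{rectangular} if it has the form $\alpha_1\Z \oplus \cdots \oplus \alpha_n\Z$ with $\alpha_i > 0$. It is \emph{stable} if its determinant is one and none of its sublattices has determinant less than one. Our main result is the following.

\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ such that for any lattice $\lat \subset \R^n$ there is a rectangular lattice $\cR$ with
\[
    \cD(\cR,\lat) \leq Cn^5
    \; .
\]
In particular, $\lat$ has a basis $\basis$ with $S(\basis) \leq Cn^5$. If $\lat$ is stable, then $\cD(\Z^n,\lat) \leq Cn^{9/2}$.
\end{theorem}

The first step of the proof is of independent interest. Seysen starts from a Korkine--Zolotarev basis, whose Gram--Schmidt vectors $\gs{b}_1,\ldots,\gs{b}_n$ satisfy $\|\gs{b}_i\| \leq n^{O(\log n)}\|\gs{b}_j\|$ for all $i \leq j$~\cite{LLS90}. Ajtai showed that this estimate is tight for such bases~\cite{Ajt08}. We show that other bases do much better.

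\begin{theorem}
\label{thm:GS_intro}
Every lattice $\lat \subset \R^n$ has a basis with $\|\gs{b}_i\| \leq n\|\gs{b}_j\|$ for all $i \leq j$. If $\lat$ is stable, then it has a basis with $1/\sqrt{n} \leq \|\gs{b}_i\| \leq \sqrt{n}$ for all $i$.
\end{theorem}

Both bounds in Theorem~\ref{thm:GS_intro} are tight up to a constant factor. Indeed, the lattices of Conway and Thompson are stable, and each of their bases has $\|\gs{b}_1\| = \|\vec{b}_1\| = \Omega(\sqrt{n})$ and $\|\gs{b}_n\| = 1/\|\vec{b}_n^*\| = O(1/\sqrt{n})$.

\subsection{Our techniques}

We borrow one step, splitting at the boundary, from the argument by which Eisenberg, Regev, and Stephens-Davidowitz~\cite{ERS22}, building on~\cite{SW16,RS24}, proved that $\Z^n$ maximizes the Epstein zeta function among stable lattices. Their proof can be read as a descent from an arbitrary stable lattice to $\Z^n$ using two moves. A lattice on the \emph{boundary} of the set of stable lattices has a proper sublattice $\lat'$ of determinant one, and it is replaced by $\lat' \oplus (\lat/\lat')$. A lattice in the \emph{interior} is perturbed without changing its determinant. Once a direct sum has appeared, the moves are applied to one summand at a time, so the descent can only stop at $\Z^n$.

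They follow the value of the zeta function along this descent. Our proof can also be read as a descent, in which we follow the distance traveled. The boundary move carries over, and it costs a polynomial amount of distortion. They obtain their interior move from the positivity of a Laplacian, while we need one whose length we can bound. If the moves are chosen in the obvious way, then each kind accumulates a factor of $n^{\Theta(\log n)}$, and these are the two losses in Seysen's proof. We remove them separately.

The obvious interior move contracts a shortest vector to length one and splits it off. To restore the determinant of the remaining summand, one rescales it by about $k^{1/(2k)}$, where $k$ is its rank, and these factors multiply to $n^{\Theta(\log n)}$. We never rescale. We instead leave the summand with a determinant that is too small, and we correct this later by making the same move in the dual lattice. To keep track of the error, we thicken the set of stable lattices, allowing sublattices to have determinant as small as $1/\Lambda$ and quotients to have determinant as large as $\Lambda$, where $\Lambda \leq \sqrt{n}$. The dichotomy survives in this larger set. A minimal counterexample cannot be on the boundary, because it would split, and it cannot be in the interior, because a primal or a dual move would be available. This proves Theorem~\ref{thm:GS_intro}. (Combining primal and dual steps is familiar from Mordell's inequality and slide reduction~\cite{GN08}.)

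After a distortion of at most $n$, a stable lattice therefore has a basis whose Gram--Schmidt vectors all have length one. We call such a lattice \emph{unipotent}. It admits the boundary move in every rank, and Seysen's method amounts to splitting it in half repeatedly, which takes $\log n$ rounds. Our observation is that the boundary move can also be run backwards. For the price of one round, we can separate the two halves and glue them together again in any way that we like. We choose the gluing so that the new lattice has a second filtration, with only three steps, each of whose quotients is close to a cubic lattice. One further round then reaches $\Z^n$.

The regluing resembles Schanuel's lemma in homological algebra. The nearly cubic sublattices that it uses come from a construction of the kind used by Paz and Schnorr~\cite{PS87} and by Sloane, Vaishampayan, and Costa~\cite{SVC11}.

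\subsection{Relationship with other problems and potential ways forward}
\label{sec:consequences}

Theorem~\ref{thm:main} shows that the successive minima $\lambda_1(\lat) \leq \cdots \leq \lambda_n(\lat)$ determine a lattice up to polynomial distortion. Let
\[
    \Delta(\lat_1,\lat_2) := \max_{i,j} \frac{\lambda_i(\lat_2)}{\lambda_i(\lat_1)} \cdot \frac{\lambda_j(\lat_1)}{\lambda_j(\lat_2)}
    \; .
\]
The next statement was proven in~\cite{BDS16} with $n^{O(\log n)}$ in place of $O(n^{20})$.

\begin{corollary}
\label{cor:minima}
For any lattices $\lat_1,\lat_2 \subset \R^n$, $\Delta(\lat_1,\lat_2) \leq \cD(\lat_1,\lat_2) \leq O(n^{20}) \cdot \Delta(\lat_1,\lat_2)$.
\end{corollary}

We also obtain a discrete John theorem with a polynomial dilation factor. Tao and Vu~\cite{TV08} proved such a theorem with the factor $n^{O(n)}$, and Berg and Henk~\cite{BH19} improved this to $n^{O(\log n)}$. (The related question about the \emph{cardinality} of the outer progression was settled by van Hintum and Keevash~\cite{HK24}.)

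\begin{corollary}
\label{cor:john}
For any origin-symmetric convex body $K \subset \R^n$ and any lattice $\lat \subset \R^n$, there are a basis $\basis$ of $\lat$ and real numbers $N_1,\ldots,N_n > 0$ such that
\[
    \{\basis\vec{z} \ : \ \vec{z} \in \Z^n,\ |z_i| \leq N_i\}
    \subseteq K \cap \lat \subseteq
    \{\basis\vec{z} \ : \ \vec{z} \in \Z^n,\ |z_i| \leq Cn^6 N_i\}
    \; .
\]
\end{corollary}

A third consequence concerns finite groups of integer matrices.

\begin{corollary}
\label{cor:groups}
Every finite subgroup of $\mathsf{GL}_n(\Z)$ is conjugate in $\mathsf{GL}_n(\Z)$ to a group of matrices whose operator norms are all $O(n^{9/2})$.
\end{corollary}

We do not determine the optimal exponent in Theorem~\ref{thm:main}, which lies between $1$ and $5$. Our proof spends $n$ to make the lattice unipotent, $n^{1/2}$ to separate different scales, and $n^{7/2}$ on the unipotent case. We pass to unipotent lattices partly because it is easy to round linear maps between them. Recent work on the reverse Minkowski theorem~\cite{LRR26} and on tensor products of stable lattices~\cite{CY26} might make it possible to round maps between stable lattices directly, and so to lower the exponent. It would also be interesting to find our bases in time $2^{O(n)}$. The proof below calls for sublattices of minimal determinant, and we make no claim about its running time.

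\section{Preliminaries}

For a matrix $E$, we write $\|E\|$ for the operator norm. The standard basis vectors are $\vec{e}_1,\vec{e}_2,\ldots$, and all direct sums are orthogonal.

\subsection{Lattices}

We allow lattices that do not have full rank in the ambient space, and we always regard them inside their own span. The lattice with basis $\basis$ has determinant $\sqrt{\det(\basis^T\basis)}$, and $\det(\{\vec0\}) := 1$. Its dual $\lat^*$ is generated by the dual basis $\basis(\basis^T\basis)^{-1}$, whose singular values are the reciprocals of those of $\basis$. In particular, $\det(\lat^*) = 1/\det(\lat)$.

A sublattice $\lat' \subseteq \lat$ is \emph{primitive} if it contains every point of $\lat$ in its span, or equivalently, if its bases extend to bases of $\lat$. In that case, the \emph{quotient} $\lat/\lat'$ is the orthogonal projection of $\lat$ onto $\spn(\lat')^\perp$. We will use the standard identities
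\begin{equation}
\label{eq:quotient}
    \det(\lat/\lat') = \det(\lat)/\det(\lat')
    \qquad\text{and}\qquad
    (\lat/\lat')^* = \lat^* \cap \spn(\lat')^\perp
    \; .
\end{equation}
Thus, the primitive sublattices of $\lat^*$ are the duals of the quotients of $\lat$. The primitive sublattices of $\lat/\lat'$ are the lattices $\lat''/\lat'$ for primitive $\lat'' \supseteq \lat'$, and $(\lat/\lat')/(\lat''/\lat') = \lat/\lat''$. Since the exterior powers of $\lat$ are discrete, some primitive sublattice of $\lat$ has minimal determinant.

The Gram--Schmidt vector $\gs{b}_i$ is the component of $\vec{b}_i$ orthogonal to $\vec{b}_1,\ldots,\vec{b}_{i-1}$. We call $\|\gs{b}_1\|,\ldots,\|\gs{b}_n\|$ the \emph{profile} of the basis. In the orthonormal coordinates given by the vectors $\gs{b}_i/\|\gs{b}_i\|$, the matrix $\basis$ is upper triangular, with the profile on its diagonal. The next claim is immediate from this description.

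\begin{claim}
\label{clm:profile}
Let $\lat$ be a lattice.
\begin{enumerate}
    \item \label{item:concatenate} If $\lat' \subseteq \lat$ is primitive, then any basis of $\lat'$, followed by lifts to $\lat$ of any basis of $\lat/\lat'$, is a basis of $\lat$. Its profile is the concatenation of the two profiles.
    \item \label{item:reverse} If $(\vec{b}_1,\ldots,\vec{b}_n)$ has profile $\ell_1,\ldots,\ell_n$, then $(\vec{b}_n^*,\ldots,\vec{b}_1^*)$ has profile $1/\ell_n,\ldots,1/\ell_1$.
\end{enumerate}
\end{claim}

A lattice is \emph{unipotent} if it has a basis with profile $1,\ldots,1$. Duals and direct sums of unipotent lattices are unipotent. So are the sublattice generated by an initial segment of such a basis and the corresponding quotient.

Hermite's constant $\gamma_k$ is the least number such that $\lambda_1(\lat)^2 \leq \gamma_k\det(\lat)^{2/k}$ for all lattices of rank $k$. We set $\Lambda_1 := 1$ and, for $n \geq 2$,
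\[
    \Lambda_n := \max_{2 \leq k \leq n} \gamma_k^{k/(2k-2)}
    \; .
\]

\begin{claim}
\label{clm:Lambda}
For all $n$, $1 \leq \Lambda_n \leq \sqrt{n}$.
\end{claim}
\begin{proof}
Since $\gamma_k \geq 1$, it suffices to show that $\gamma_k^k \leq k^{k-1}$ for $k \geq 2$. For $k = 2$, we have $\gamma_2^2 = 4/3$. For $k \geq 3$, we use the classical bound $\gamma_k \leq 1+k/4$ (see~\cite[Ch.~II]{MH73}), which reduces the claim to $k \leq (4k/(k+4))^k$. The right-hand side exceeds $5$ when $k = 3$, and it is at least $2^k$ when $k \geq 4$.
\end{proof}

\subsection{Stable lattices}

Every lattice is assembled from multiples of stable lattices, by the following result of Stuhler and Grayson.

\begin{proposition}[\cite{Stu76,Gra84}]
\label{prop:canonical}
Every non-zero lattice $\lat$ has a unique chain of primitive sublattices $\{\vec0\} = \lat_0 \subsetneq \lat_1 \subsetneq \cdots \subsetneq \lat_r = \lat$ for which there are numbers $0 < \sigma_1 < \cdots < \sigma_r$ such that each $\sigma_i^{-1} \cdot (\lat_i/\lat_{i-1})$ is stable.
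\end{proposition}

This chain is the \emph{canonical filtration} of $\lat$.

For $\Lambda \geq 1$, we say that $\lat$ is \emph{$\Lambda$-stable} if
\[
    \det(\lat') \geq 1/\Lambda
    \qquad\text{and}\qquad
    \det(\lat/\lat') \leq \Lambda
\]
for every primitive sublattice $\lat' \subseteq \lat$, including $\{\vec0\}$ and $\lat$. Stable lattices are $\Lambda$-stable for all $\Lambda \geq 1$. By Eq.~\eqref{eq:quotient}, the dual of a $\Lambda$-stable lattice is $\Lambda$-stable.

We say that a $\Lambda$-stable lattice $\lat$ is a \emph{boundary lattice} if the minimal determinant of a primitive sublattice is attained by some $\lat'$ with $0 < \rank(\lat') < \rank(\lat)$. When $\Lambda = 1$, these are exactly the lattices on the boundary of the set of stable lattices (see~\cite{RS24,ERS22}).

\begin{claim}
\label{clm:boundary}
If $\lat$ is $\Lambda$-stable and $\lat' \subseteq \lat$ is a primitive sublattice of minimal determinant, then $\lat'$ and $\lat/\lat'$ are $\Lambda$-stable.
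\end{claim}
\begin{proof}
Primitive sublattices of $\lat'$ are primitive in $\lat$, and quotients of $\lat/\lat'$ are quotients of $\lat$. This gives two of the four conditions. The other two follow from minimality. A quotient $\lat'/\lat''$ has determinant $\det(\lat')/\det(\lat'') \leq 1$, and a primitive sublattice $\lat''/\lat'$ of $\lat/\lat'$ has determinant $\det(\lat'')/\det(\lat') \geq 1$.
\end{proof}

\subsection{The cost of passing to a direct sum}

Distortion is symmetric, it is unchanged by scaling or rotating either lattice, and it satisfies $\cD(\lat_1,\lat_3) \leq \cD(\lat_1,\lat_2)\cD(\lat_2,\lat_3)$. To bound the distortion of the boundary move, we need to round matrices in the operator norm. The following lemma comes from a randomized form of Babai's nearest-plane algorithm~\cite{Bab86,Kle00}. Its proof is in Appendix~\ref{app:rounding}.

\begin{lemma}
\label{lem:rounding}
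Let $\Gamma$ be a lattice in the space of real $a \times b$ matrices with the Frobenius inner product, where $a,b \leq n$. Suppose that $\Gamma$ has a basis whose Gram--Schmidt vectors all have length at most $\delta$. Then, for any $F \in \spn(\Gamma)$, there is an $E \in F + \Gamma$ with $\|E\| \leq 4\delta\sqrt{n}$.
\end{lemma}

Given a partition of $\{1,\ldots,n\}$ into $r$ intervals, we write $i \prec j$ if $i$ lies in an earlier interval than $j$. We call an $n \times n$ matrix \emph{strict} if its $(i,j)$ entry vanishes unless $i \prec j$. A strict matrix $E$ satisfies $E^r = 0$. The product of a strict matrix and an upper triangular matrix, in either order, is strict.

\begin{lemma}
\label{lem:split}
Let $\basis$ be an upper triangular $n \times n$ matrix with diagonal entries $\ell_1,\ldots,\ell_n > 0$. Fix a partition of $\{1,\ldots,n\}$ into intervals such that $\ell_i \leq \delta\ell_j$ whenever $i \prec j$, and let $\basis_0$ be the corresponding block diagonal part of $\basis$. Then, there are a strict integer matrix $Z$ and a strict real matrix $E$ such that
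\[
    \basis(I+Z) = (I+E)\basis_0
    \qquad\text{and}\qquad
    \|E\| \leq 4\delta\sqrt{n}
    \; .
\]
In particular, $\basis\Z^n = (I+E)\basis_0\Z^n$.
\end{lemma}
\begin{proof}
The equation says that $E = F + \basis Z\basis_0^{-1}$, where $F := (\basis-\basis_0)\basis_0^{-1}$ is strict. Let $\Gamma$ consist of the matrices $\basis Z\basis_0^{-1}$ with $Z$ strict and integral. This lattice spans the space of strict matrices, and it has the basis $\basis\vec{e}_i\vec{e}_j^T\basis_0^{-1}$ for $i \prec j$. The $(i,j)$ entry of this basis element is $\ell_i/\ell_j$, and its other non-zero entries are in positions $(i',j')$ with $i' \leq i$ and $j' \geq j$. If we list the pairs $(i,j)$ in order of decreasing $j-i$, then the basis is triangular, so its Gram--Schmidt vectors have lengths $\ell_i/\ell_j \leq \delta$. Lemma~\ref{lem:rounding} now provides $E$ and $Z$. The last assertion holds because $I+Z \in \mathsf{GL}_n(\Z)$.
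\end{proof}

It costs no more to pass from one gluing of two unipotent lattices to any other.

\begin{corollary}
\label{cor:reglue}
Let $\lat,\cM \subset \R^n$ be lattices with a common primitive sublattice $\cK$ such that $\lat/\cK = \cM/\cK$. If $\cK$ and $\lat/\cK$ are unipotent, then $\cD(\lat,\cM) \leq 25n$.
\end{corollary}
\begin{proof}
In suitable orthonormal coordinates, $\lat$ and $\cM$ have bases
\[
    \begin{pmatrix} U_1 & F \\ 0 & U_2 \end{pmatrix}
    \qquad\text{and}\qquad
    \begin{pmatrix} U_1 & F' \\ 0 & U_2 \end{pmatrix}
    \; ,
\]
where $U_1$ and $U_2$ are upper triangular with ones on the diagonal. Apply Lemma~\ref{lem:split}, with two intervals and $\delta = 1$, to the matrix of the same form with upper right block $F'-F$. The upper right blocks of the resulting matrices are an integer matrix $Z_0$ and a matrix $E_0$ with $U_1Z_0 + F' - F = E_0U_2$ and $\|E_0\| \leq 4\sqrt{n}$. Hence,
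\[
    \begin{pmatrix} I & E_0 \\ 0 & I \end{pmatrix}
    \begin{pmatrix} U_1 & F \\ 0 & U_2 \end{pmatrix}
    =
    \begin{pmatrix} U_1 & F' \\ 0 & U_2 \end{pmatrix}
    \begin{pmatrix} I & Z_0 \\ 0 & I \end{pmatrix}
    \; .
\]
The leftmost matrix therefore maps $\lat$ onto $\cM$. Both it and its inverse have norm at most $1+4\sqrt{n} \leq 5\sqrt{n}$.
\end{proof}

\section{An inequality for the Gram--Schmidt vectors}

In this section, we carry out the descent inside the set of $\Lambda$-stable lattices.

\begin{theorem}
\label{thm:GS}
Let $\Lambda := \Lambda_n$. Every $\Lambda$-stable lattice of rank at most $n$ has a basis whose profile lies in $[1/\Lambda,\Lambda]$.
\end{theorem}
\begin{proof}
Suppose not, and let $\lat$ be a counterexample of least rank $k$. A $\Lambda$-stable lattice has determinant in $[1/\Lambda,\Lambda]$, so $k \geq 2$. By Item~\ref{item:reverse} of Claim~\ref{clm:profile}, $\lat^*$ is a counterexample as well.

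Assume first that $\lat$ is a boundary lattice, and let $\lat'$ be a primitive sublattice of minimal determinant with $0 < \rank(\lat') < k$. By Claim~\ref{clm:boundary}, $\lat'$ and $\lat/\lat'$ are $\Lambda$-stable. They have lower rank, so both have bases with profile in $[1/\Lambda,\Lambda]$. By Item~\ref{item:concatenate} of Claim~\ref{clm:profile}, so does $\lat$, which is a contradiction.

So, the minimal determinant is attained by $\{\vec0\}$ or by $\lat$. In the second case, every quotient of $\lat$ has determinant at most one, and thus every primitive sublattice of $\lat^*$ has determinant at least one. Replacing $\lat$ by $\lat^*$ if necessary, we may therefore assume that
\begin{equation}
\label{eq:no_dense}
    \det(\lat'') \geq 1 \quad\text{for every primitive sublattice } \lat'' \subseteq \lat
    \; .
\end{equation}
Let $\vec{x}$ be a shortest non-zero vector of $\lat$, so that $\Z\vec{x}$ is primitive. Using Eq.~\eqref{eq:no_dense}, the bound $\det(\lat) \leq \Lambda$, and the definition of $\Lambda_n$, we get
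\[
    1 \leq \|\vec{x}\| \leq \sqrt{\gamma_k} \cdot \Lambda^{1/k} \leq \Lambda^{1-1/k} \cdot \Lambda^{1/k} = \Lambda
    \; .
\]
The lattice $\lat/\Z\vec{x}$ is $\Lambda$-stable. Indeed, its quotients are quotients of $\lat$, and by Eq.~\eqref{eq:no_dense} its primitive sublattices have determinant $\det(\lat'')/\|\vec{x}\| \geq 1/\Lambda$. It has rank $k-1$, so it has a basis with profile in $[1/\Lambda,\Lambda]$. Placing $\vec{x}$ in front of lifts of this basis gives such a basis of $\lat$, which is again a contradiction.
\end{proof}

\begin{corollary}
\label{cor:GS_general}
For any lattice $\lat \subset \R^n$, there are a basis $\basis$ and numbers $0 < s_1 \leq \cdots \leq s_n$ such that $s_i/\sqrt{n} \leq \|\gs{b}_i\| \leq \sqrt{n} \cdot s_i$ for all $i$. If $\lat$ is stable, then we can take $s_1 = \cdots = s_n = 1$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:GS} and Claim~\ref{clm:Lambda} to each of the stable lattices $\sigma_j^{-1} \cdot (\lat_j/\lat_{j-1})$ in Proposition~\ref{prop:canonical}, and concatenate the resulting bases of the quotients $\lat_j/\lat_{j-1}$. We set $s_i := \sigma_j$ when $\vec{b}_i$ comes from the $j$th quotient.
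\end{proof}

Theorem~\ref{thm:GS_intro} follows, since $\|\gs{b}_i\| \leq \sqrt{n} \cdot s_i \leq \sqrt{n} \cdot s_j \leq n\|\gs{b}_j\|$ for $i \leq j$.

\section{The distortion of a unipotent lattice}

Throughout this section, $R := 40\sqrt{n}$. We first show that a unipotent lattice has a nearly cubic primitive sublattice of corank one, whose determinant we can prescribe up to a constant factor.

\begin{lemma}
\label{lem:frame}
Any unipotent lattice $\lat$ of rank $m$, where $2 \leq m \leq n$, has a primitive sublattice $\cX$ of rank $m-1$ such that
\[
    R^{m-1} \leq \det(\cX) \leq 9R^{m-1}
\]
and $\cX$ has a basis whose singular values all lie in $[R/4,9R/4]$.
\end{lemma}
\begin{proof}
Choose coordinates in which $\lat$ has an upper triangular basis $\vec{a}_1,\ldots,\vec{a}_m$ with ones on the diagonal. Let $\lat_j$ be generated by $\vec{a}_1,\ldots,\vec{a}_j$, so that its span is that of $\vec{e}_1,\ldots,\vec{e}_j$. Call an $m \times (m-1)$ matrix \emph{admissible} if its $j$th column $\vec{x}_j$ lies in $\vec{a}_{j+1} + \lat_j$ for every $j$. In that case, $\vec{a}_1,\vec{x}_1,\ldots,\vec{x}_j$ generate $\lat_{j+1}$, by induction on $j$. So, every admissible matrix is a basis of a primitive sublattice of rank $m-1$.

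Let $J := (\vec{e}_1,\ldots,\vec{e}_{m-1})$. We claim that for every real $r$ there is an admissible matrix $X^{(r)}$ with
\begin{equation}
\label{eq:near_rJ}
    \|X^{(r)} - rJ\| \leq R/8
    \; .
\end{equation}
Let $\Gamma$ be the lattice of $m \times (m-1)$ matrices whose $j$th column lies in $\lat_j$ for every $j$. It is the direct sum of $\lat_1,\ldots,\lat_{m-1}$, so it is unipotent. The matrix $F$ with columns $\vec{a}_{j+1} - \vec{e}_{j+1} - r\vec{e}_j$ lies in $\spn(\Gamma)$. Lemma~\ref{lem:rounding} gives an $E \in F + \Gamma$ with $\|E\| \leq 4\sqrt{n}$. Then, $X^{(r)} := rJ + (\vec{e}_2,\ldots,\vec{e}_m) + E$ is admissible, and Eq.~\eqref{eq:near_rJ} holds because $1 + 4\sqrt{n} \leq R/8$.

It remains to adjust the determinant. For $0 \leq t \leq m-1$, let $X_t$ be the admissible matrix that takes its first $t$ columns from $X^{(2R)}$ and the rest from $X^{(R/2)}$. Let $V_t$ be the determinant of the lattice that it generates. By Eq.~\eqref{eq:near_rJ}, $X_t$ is within $R/4$ in operator norm of a matrix with orthogonal columns of lengths $2R$ or $R/2$. Its singular values therefore lie in $[R/4,9R/4]$, and so does the distance from any of its columns to the span of the others. Since $X_t$ and $X_{t+1}$ differ in only one column, it follows that $V_{t+1} \leq 9V_t$. Eq.~\eqref{eq:near_rJ} also gives
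\[
    V_0 \leq (5R/8)^{m-1} < R^{m-1} < (15R/8)^{m-1} \leq V_{m-1}
    \; .
\]
The first $t$ with $V_t \geq R^{m-1}$ yields the required sublattice.
\end{proof}

We now apply this lemma to one half of a unipotent lattice and to the dual of the other half. This leaves one very short direction and one very long direction unaccounted for, and we choose the gluing so that they cancel.

\begin{proposition}
\label{prop:unipotent}
There is an absolute constant $C_0$ such that $\cD(\lat,\Z^n) \leq C_0n^{7/2}$ for any unipotent lattice $\lat \subset \R^n$.
\end{proposition}
\begin{proof}
We begin with an observation. Suppose that $\basis$ is block upper triangular with at most three diagonal blocks, each of which is an identity matrix. Lemma~\ref{lem:split} gives $\basis\Z^n = (I+E)\Z^n$ with $\|E\| \leq 4\sqrt{n}$ and $E^3 = 0$. Since $(I+E)^{-1} = I - E + E^2$, we get
\begin{equation}
\label{eq:three_steps}
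    \cD(\basis\Z^n,\Z^n) \leq (1+4\sqrt{n})(1+4\sqrt{n}+16n) \leq 105n^{3/2}
    \; .
\end{equation}
This proves the proposition for $n \leq 3$, so we assume that $n \geq 4$.

Fix a basis of $\lat$ with profile $1,\ldots,1$. Let $\cK$ be generated by its first $\lceil n/2 \rceil$ vectors, and let $\cQ := \lat/\cK$. The lattices $\cK$, $\cK^*$, and $\cQ$ are unipotent, and each has rank at least two. Let $\cX \subset \cQ$ and $\cY \subset \cK^*$ be the sublattices given by Lemma~\ref{lem:frame}. As $\rank(\cY) - \rank(\cX)$ is $0$ or $1$,
\begin{equation}
\label{eq:ratio}
    1/9 \leq \det(\cY)/\det(\cX) \leq 9R
    \; .
\end{equation}
Choose $\vec{u}$ with $\cQ = \cX + \Z\vec{u}$, and let $\vec{u}_\perp$ be its component orthogonal to $\spn(\cX)$. Let $\vec{v}$ generate the rank-one lattice $\cK \cap \spn(\cY)^\perp$. Because $\cY$ is primitive, Eq.~\eqref{eq:quotient} shows that $(\cK/\Z\vec{v})^* = \cK^* \cap \vec{v}^\perp = \cY$. Both $\cK$ and $\cQ$ have determinant one, and so
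\[
    \|\vec{u}_\perp\| = 1/\det(\cX)
    \qquad\text{and}\qquad
    \|\vec{v}\| = \det(\cY)
    \; .
\]
Set $q := \lceil \det(\cX) \rceil$, and define the reglued lattice
\[
    \cM := \cK + \cX + \Z(\vec{u} + \vec{v}/q)
    \; .
\]
A basis of $\cX$ together with $\vec{u} + \vec{v}/q$ projects along $\spn(\cK)$ to a basis of $\cQ$. So, $\cM$ is a lattice, $\cK$ is primitive in $\cM$, and $\cM/\cK = \cQ$. By Corollary~\ref{cor:reglue},
\begin{equation}
\label{eq:L_to_M}
    \cD(\lat,\cM) \leq 25n
    \; .
\end{equation}

Now consider the sublattices
\[
    \cM_1 := \cX
    \qquad\text{and}\qquad
    \cM_2 := \cX + \Z\vec{v} + \Z(\vec{u} + \vec{v}/q)
    \; .
\]
They are primitive in $\cM$, since $\vec{v}$ extends to a basis of $\cK$. We claim that each of $\cM_1$, $\cM_2/\cM_1$, and $\cM/\cM_2$ has a basis whose singular values lie in the interval $[4/(9R),18R]$.

For $\cM_1$, this is part of Lemma~\ref{lem:frame}. Next, $\spn(\cM_2) = \spn(\cQ) + \R\vec{v}$, so $\cM/\cM_2 = \cK/\Z\vec{v} = \cY^*$. By Lemma~\ref{lem:frame}, this lattice has a basis with singular values in $[4/(9R),4/R]$. Finally, $\cM_2/\cM_1$ is generated by $\vec{v}$ and $\vec{u}_\perp + \vec{v}/q$, and hence also by $q\vec{u}_\perp$ and $\vec{u}_\perp + \vec{v}/q$. In the orthonormal coordinates given by the directions of $\vec{u}_\perp$ and $\vec{v}$, the latter basis is
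\[
    \begin{pmatrix} \alpha & 0 \\ 0 & \beta \end{pmatrix}
    \begin{pmatrix} 1 & 1/q \\ 0 & 1 \end{pmatrix}
    \; , \qquad\text{where}\qquad
    \alpha := \frac{q}{\det(\cX)}
    \quad\text{and}\quad
    \beta := \frac{\det(\cY)}{q}
    \; .
\]
We have $1 \leq \alpha \leq 2$, and then $1/18 \leq \beta \leq 9R$ by Eq.~\eqref{eq:ratio}. The second factor and its inverse have norm at most $2$. So, the singular values lie in $[1/36,18R]$, and the claim follows because $R \geq 40$.

Lift these three bases to a basis $\mathbf{M}$ of $\cM$. In orthonormal coordinates adapted to the chain $\cM_1 \subset \cM_2 \subset \cM$, the matrix $\mathbf{M}$ is block upper triangular, and its diagonal blocks are the three bases. Let $G$ be its block diagonal part. Then, $\kappa(G) \leq 18R \cdot 9R/4 \leq 41R^2$, and Eq.~\eqref{eq:three_steps} applies to $G^{-1}\mathbf{M}$. Together with Eq.~\eqref{eq:L_to_M}, this gives
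\[
    \cD(\lat,\Z^n) \leq 25n \cdot 41R^2 \cdot 105n^{3/2} = O(n^{7/2})
    \; . \qedhere
\]
\end{proof}

\begin{corollary}
\label{cor:flat}
If $\lat \subset \R^n$ has a basis with profile in $[1/\sqrt{n},\sqrt{n}]$, then $\cD(\lat,\Z^n) \leq C_0n^{9/2}$.
\end{corollary}
\begin{proof}
The linear map that sends each $\gs{b}_i$ to $\gs{b}_i/\|\gs{b}_i\|$ has condition number at most $n$, and it maps $\lat$ onto a unipotent lattice.
\end{proof}

\section{Proof of the main theorem}

For stable lattices, the bound $\cD(\Z^n,\lat) \leq C_0n^{9/2}$ follows from Corollaries~\ref{cor:GS_general} and~\ref{cor:flat}. A general lattice may have many different scales. We round them so that distinct scales are far apart, after which they can all be split at once.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\basis$ and $s_1 \leq \cdots \leq s_n$ be as in Corollary~\ref{cor:GS_general}, and choose orthonormal coordinates in which $\basis$ is upper triangular with diagonal entries $\|\gs{b}_i\|$. Let $g := 8\sqrt{n}$, and let $\ell_i$ be the largest number of the form $g^e$ with $e \in \Z$ that does not exceed $s_i$. The diagonal matrix $D$ with entries $\ell_i/\|\gs{b}_i\|$ has all of these entries in $[1/(g\sqrt{n}),\sqrt{n}]$, so $\kappa(D) \leq gn = 8n^{3/2}$.

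The matrix $D\basis$ is upper triangular with diagonal entries $\ell_1 \leq \cdots \leq \ell_n$. Partition $\{1,\ldots,n\}$ into the maximal intervals on which $\ell_i$ is constant. Then, $\ell_i \leq \ell_j/g$ whenever $i \prec j$. By Lemma~\ref{lem:split},
\[
    D\lat = (I+E)(\lat_1 \oplus \cdots \oplus \lat_r)
    \qquad\text{with}\qquad
    \|E\| \leq 4\sqrt{n}/g = 1/2
    \; ,
\]
where $\lat_j$ is generated by the $j$th diagonal block of $D\basis$. In particular, $\kappa(I+E) \leq 3$.

Each $\lat_j$ is a multiple of a unipotent lattice of some rank $n_j \leq n$. By Proposition~\ref{prop:unipotent}, there is a linear map $T_j$ from $\lat_j$ onto a multiple of $\Z^{n_j}$ with $\kappa(T_j) \leq C_0n^{7/2}$, and we may scale it so that $\|T_j\| = 1$. The direct sum of these maps has condition number at most $C_0n^{7/2}$, and it sends $\lat_1 \oplus \cdots \oplus \lat_r$ onto a rectangular lattice $\cR$. Therefore,
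\[
    \cD(\cR,\lat) \leq 8n^{3/2} \cdot 3 \cdot C_0n^{7/2} = Cn^5
    \; ,
\]
where $C := 24C_0$.

Finally, write $\cR = \alpha_1\Z \oplus \cdots \oplus \alpha_n\Z$ and $\lat = T\cR$ with $\kappa(T) \leq Cn^5$. The vectors $\vec{b}_i := \alpha_iT\vec{e}_i$ form a basis of $\lat$ with dual basis $\vec{b}_i^* = \alpha_i^{-1}(T^{-1})^T\vec{e}_i$. So, $\|\vec{b}_i\| \cdot \|\vec{b}_i^*\| \leq \kappa(T)$ for all $i$.
\end{proof}

We end by deriving the statements in Section~\ref{sec:consequences}.

\begin{proof}[Proof of Corollary~\ref{cor:minima}]
If $T\lat_1 = \lat_2$, then $\lambda_i(\lat_2) \leq \|T\|\lambda_i(\lat_1)$ and $\lambda_j(\lat_1) \leq \|T^{-1}\|\lambda_j(\lat_2)$. This shows that $\Delta \leq \cD$. Like $\cD$, the function $\Delta$ is symmetric and satisfies the multiplicative triangle inequality. The two functions agree on pairs of rectangular lattices, as one sees by matching the sides in increasing order of length. Let $\cR_1$ and $\cR_2$ be rectangular lattices with $\cD(\cR_i,\lat_i) \leq Cn^5$. Then,
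\[
    \cD(\lat_1,\lat_2) \leq (Cn^5)^2 \cdot \Delta(\cR_1,\cR_2) \leq (Cn^5)^4 \cdot \Delta(\lat_1,\lat_2)
    \; . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:john}]
The statement is invariant under linear maps. By John's theorem, we may therefore assume that $K$ contains the Euclidean unit ball and is contained in the ball of radius $\sqrt{n}$. Take $T$, $\alpha_i$, and $\vec{b}_i = \alpha_iT\vec{e}_i$ as at the end of the proof of Theorem~\ref{thm:main}, and set $N_i := 1/(\sqrt{n}\,\alpha_i\|T\|)$. If $|z_i| \leq N_i$ for all $i$, then $\|\basis\vec{z}\| \leq \|T\|(\sum_i\alpha_i^2z_i^2)^{1/2} \leq 1$. Conversely, if $\basis\vec{z} \in K$, then $\alpha_i|z_i| \leq \|T^{-1}\basis\vec{z}\| \leq \sqrt{n}\|T^{-1}\|$, so $|z_i| \leq n\kappa(T)N_i \leq Cn^6N_i$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Let $G \subset \mathsf{GL}_n(\Z)$ be finite. By averaging, choose a $G$-invariant inner product on $\R^n$, and let $\lat$ be $\Z^n$ with this inner product. The canonical filtration of $\lat$ is unique, so $G$ preserves it. Hence, $G$ also preserves the mutually orthogonal subspaces $\spn(\lat_i/\lat_{i-1})$. By rescaling the inner product on each of them, we can make every quotient $\lat_i/\lat_{i-1}$ stable while keeping the inner product $G$-invariant. Theorem~\ref{thm:GS} and Claim~\ref{clm:profile} then give a basis with profile in $[1/\sqrt{n},\sqrt{n}]$. By Corollary~\ref{cor:flat}, $\lat$ has a basis $\basis$ with $\kappa(\basis) \leq C_0n^{9/2}$ in orthonormal coordinates. In this basis, each element of $G$ has the matrix $\basis^{-1}O\basis$ for some orthogonal $O$, whose norm is at most $\kappa(\basis)$.
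\end{proof}

\appendix

\section{Rounding in the operator norm}
\label{app:rounding}

Here we prove Lemma~\ref{lem:rounding}, by combining randomized rounding with a standard net argument.

Let $G_1,\ldots,G_N$ be the given basis of $\Gamma$, with Gram--Schmidt vectors $\widetilde{G}_1,\ldots,\widetilde{G}_N$. For integers $z_1,\ldots,z_N$, write
\[
    E := F + \sum_i z_iG_i = \sum_i c_i\widetilde{G}_i
    \; .
\]
The difference $c_i - z_i$ depends only on $z_{i+1},\ldots,z_N$. We choose $z_N,z_{N-1},\ldots,z_1$ at random, in this order. At step $i$, let $\theta \in [0,1)$ be the fractional part of $c_i - z_i$. We choose $z_i$ so that $c_i = \theta$ with probability $1-\theta$ and $c_i = \theta-1$ with probability $\theta$. Given the earlier choices, $c_i$ has mean zero and takes values in an interval of length one. Applying Hoeffding's lemma at each step, we get, for any matrix $W$ with Frobenius norm one and any $t \in \R$,
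\[
    \mathbb{E}\big[e^{t\inner{E,W}}\big]
    \leq \exp\Big(\frac{t^2}{8}\sum_i\inner{\widetilde{G}_i,W}^2\Big)
    \leq e^{t^2\delta^2/8}
    \; .
\]
Taking $t = 8\sqrt{n}/\delta$ in Markov's inequality gives $\Pr[\inner{E,W} \geq 2\delta\sqrt{n}] \leq e^{-8n}$.

The unit spheres of $\R^a$ and $\R^b$ have $(1/4)$-nets with at most $9^n$ points each. The norm $\|E\|$ is at most twice the maximum of $\vec{x}^TE\vec{y} = \inner{E,\vec{x}\vec{y}^T}$ over $\vec{x}$ and $\vec{y}$ in these nets (see~\cite[Ch.~4]{Ver18}). So, $\Pr[\|E\| > 4\delta\sqrt{n}] \leq 81^ne^{-8n} < 1$, and some outcome satisfies the required bound. \qed

\end{document}
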